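\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\title[Partial regularity without upper growth conditions]{Partial regularity for convex variational integrals without upper growth conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of
\begin{equation*}
\mathcal F[u]:=\int_\Omega f(Du)\,dx,\qquad u:\Omega\subset\R^n\to\R^N,
\end{equation*}
for integrands that are strongly $p$-convex, $p>n-1$, and have no further structure. For the Dirichlet problem with sufficiently integrable data we prove partial $C^{1,\alpha}$-regularity with no upper bound on $f$. This covers, in every dimension, uniformly convex integrands that blow up on the boundary of a bounded set of matrices. For arbitrary local minimizers we find the critical growth exponent: under $f(z)\lesssim\exp(|z|^\beta)$ the singular set has Hausdorff dimension less than $n$ if $\beta<\frac p{n-1}$, and it can have almost full measure if $\beta>\frac p{n-1}$.
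\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with partial regularity for minimizers of
\begin{equation}\label{eq:int}
\mathcal F[u]:=\int_\Omega f(Du)\,dx
\end{equation}
among maps $u:\Omega\to\R^N$, $N\geq1$, on a bounded domain $\Omega\subset\R^n$, $n\geq2$. The integrand is controlled only from below.

\begin{assumption}\label{ass}
The function $f:\R^{N\times n}\to[0,\infty]$ is convex and lower semicontinuous, the set $\K:=\{f<\infty\}$ is open and non-empty, and $f\in C^2(\K)$. There are $p\geq2$ and $\nu>0$ such that
\begin{equation*}
\langle\partial^2f(z)\xi,\xi\rangle\geq\nu(1+|z|^2)^{\frac{p-2}2}|\xi|^2\qquad\mbox{for all $z\in\K$, $\xi\in\R^{N\times n}$.}
\end{equation*}
\end{assumption}

For $N>1$ minimizers may be singular even if $\partial^2f$ is bounded \cite{SY}. Without such a bound, unbounded gradients occur already for $n=2$ and polynomial boundary values \cite[Proposition~4.6]{CK}. One therefore asks for regularity outside a closed null set. Under standard $p$-growth this is classical, see \cite{Ev,Giu}. Beyond that case, the theory started by Marcellini \cite{Mar91} offers two kinds of results.
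\begin{itemize}
\item[(A)] If $|\partial^2f(z)|\lesssim(1+|z|)^{q-2}$, local minimizers are partially regular when $\frac qp<1+\frac2n$, by Bildhauer and Fuchs \cite{BF01}. For $n\geq3$, Sch\"affner \cite{Sch} relaxed this to $\frac qp<1+\frac2{n-1}$. For $n=2$ and $q<2p$ there is full regularity \cite{BF03}.
\item[(B)] If $f$ depends only on $|z|$, then under suitable conditions on the profile one has everywhere regularity even for exponential and faster growth \cite{Mar96,BM}.
\end{itemize}
Larger polynomial gaps are reached in \cite{DKK} under a Legendre-type bound on $\partial^2f$. Quasiconvex integrands with $(p,q)$-growth are treated in \cite{Schm,GK}, and certain singular energies in \cite{EKT}. We are not aware of a partial regularity theorem for general convex integrands of superpolynomial growth with $N>1$.

Our first result shows that for $p>n-1$ the Dirichlet problem needs no upper bound at all. We call the open set
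\begin{equation*}
\Omega_0:=\{x\in\Omega\,:\,\mbox{$u$ is $C^1$ near $x$ and $Du(x)\in\K$}\}
\end{equation*}
the regular set of $u$.

\begin{theorem}\label{T:1}
Let Assumption~\ref{ass} hold with $p>n-1$. Let $g\in W^{1,p}(\Omega,\R^N)$ satisfy
\begin{equation}\label{eq:data}
f(z_0+\lambda(Dg-z_0))\in L^1(\Omega)\qquad\mbox{for some $z_0\in\K$ and $\lambda>1$,}
\end{equation}
and let $u$ minimize $\mathcal F$ in $g+W_0^{1,p}(\Omega,\R^N)$. Then:
\begin{itemize}
\item[(i)] $|\Omega\setminus\Omega_0|=0$, and $u\in C^{1,\alpha}_{\rm loc}(\Omega_0,\R^N)$ for every $\alpha\in(0,1)$.
\item[(ii)] Up to a set of Hausdorff dimension at most $n-1+\frac{n-1}p$, every point of $\Omega\setminus\Omega_0$ is a Lebesgue point of $Du$ with Lebesgue value in $\partial\K$. In particular, if $f$ is finite,
\begin{equation}\label{eq:dim}
\dim_{\mathcal H}(\Omega\setminus\Omega_0)\leq n-1+\frac{n-1}p<n.
\end{equation}
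\end{itemize}
\end{theorem}

For finite $f$, every Lipschitz datum satisfies \eqref{eq:data}. Thus one may take $f=(1+|z|^2)^{p/2}+h$ with an arbitrary convex function $0\leq h\in C^2(\R^{N\times n})$. If $\K$ is bounded, Assumption~\ref{ass} with $p=2$ implies the same assumption for every $p$. Theorem~\ref{T:1} then applies in every dimension, for every shape of $\K$ and every rate of blow-up at $\partial\K$.

We next drop the boundary condition.

\begin{definition}
A map $u\in W^{1,1}_{\rm loc}(\Omega,\R^N)$ with $f(Du)\in L^1_{\rm loc}(\Omega)$ is a local minimizer of $\mathcal F$ if
\begin{equation*}
\int_{{\rm supp}\,\varphi}f(Du)\,dx\leq\int_{{\rm supp}\,\varphi}f(Du+D\varphi)\,dx
\end{equation*}
whenever $\varphi\in W^{1,1}(\Omega,\R^N)$ has compact support in $\Omega$.
\end{definition}

For local minimizers an upper bound is needed. The next two theorems locate the threshold, which lies far above any polynomial.

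\begin{theorem}\label{T:2}
Let Assumption~\ref{ass} hold with $p>n-1$, and suppose that
\begin{equation}\label{eq:exp}
f(z)\leq L\exp(|z|^\beta)\qquad\mbox{for all $z\in\R^{N\times n}$,}
\end{equation}
where $L<\infty$ and $0<\beta<\frac p{n-1}$. Then every local minimizer $u$ of $\mathcal F$ satisfies \eqref{eq:dim}, and $u\in C^{1,\alpha}_{\rm loc}(\Omega_0,\R^N)$ for every $\alpha\in(0,1)$.
\end{theorem}

\begin{theorem}\label{T:3}
There is an absolute constant $N_0$ with the following property. Let $n\geq2$, $N\geq N_0$, $p\geq2$, $\beta>\frac p{n-1}$ and $\delta>0$. Then there are an integrand $f\in C^\infty(\R^{N\times n})$ satisfying Assumption~\ref{ass} and \eqref{eq:exp}, a local minimizer $u$ of $\mathcal F$ on $\Omega=(0,1)^n$ with $\mathcal F[u]<\infty$, and a set $\Sigma\subset\Omega$ with $|\Sigma|\geq1-\delta$, such that $Du$ is essentially unbounded in every neighborhood of every point of $\Sigma$.
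\end{theorem}

For uniformly convex integrands in the plane, the critical growth is therefore $\exp(|z|^2)$. We leave open the borderline cases $\beta=\frac p{n-1}$ and $p=n-1$. We do not claim that the bound \eqref{eq:dim} is optimal, and we have not tried to make $N_0$ small.

\smallskip

We now explain the ideas. Let $\sigma=\partial f(Du)$ be the stress. With no upper bound on $f$, we measure the distance of $Du$ from a matrix $A$ by the average of
\begin{equation*}
e:=\langle\sigma-\partial f(A),Du-A\rangle.
\end{equation*}
Convexity and the behavior of $f$ near $A$ already give $|\sigma-\partial f(A)|\lesssim\sqrt e+e$. Since ${\rm div}\,\sigma=0$, the integral of $e$ over a ball is a flux through its boundary. For $p>n-1$ and a well chosen sphere, this flux can be estimated by $L^1$--$L^\infty$ duality. This leads to Theorem~\ref{T:1}.

For a local minimizer the stress is not known to be integrable. The flux identity shows that, on spheres where mollified gradients have size $M$, a very large stress must grow in the radial direction at an exponential rate of order $M^{p/(n-1)}$. If $\beta<\frac p{n-1}$, it would become infinite before reaching the boundary. This gives Theorem~\ref{T:2}.

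For Theorem~\ref{T:3} we show that such growth really occurs. We construct a periodic map supported in a tube, whose gradient is pressed against the boundary of a convex set by a divergence-free field that decays exponentially along the tube. Thin copies of this tube cost almost no energy, but carry large gradients across the domain.

Several tools are taken from earlier work. The use of good spheres goes back to \cite{FM} and, in the regularity theory of non-uniformly elliptic problems, to \cite{BS,Sch}; for convex integrands of arbitrary growth with $p>n-1$ it is used in \cite{RS}. Approximation of $f$ from below, and bounds on the stress under a condition like \eqref{eq:data}, are from \cite{CKP14,CKP15}. The blow-up scheme is that of \cite{Ev}.

\section{Preliminary results}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:exp} we assume $p>n-1$ and set
\begin{equation*}
\gamma:=1-\frac{n-1}p\in(0,1).
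\end{equation*}
We write $S_r:=\partial B_r$, and $(v)_B$ for the mean of $v$ over $B$. We fix an even mollifier $0\leq\varrho\in C_c^\infty(B_1)$ that is positive on $\overline B_{1/2}$, and put $v_\e:=v*\varrho_\e$ with $\varrho_\e:=\e^{-n}\varrho(\cdot/\e)$.

If $\sigma\in L^{p'}(B_1,\R^{N\times n})$ is divergence-free and $v\in W^{1,p}(B_1,\R^N)$, then testing with $v$ times radial cut-off functions gives
\begin{equation}\label{eq:flux}
\int_{B_r}\langle\sigma,Dv\rangle\,dx\leq\int_{S_r}|\sigma||v|\,d\mathcal H^{n-1}\qquad\mbox{for a.e.\ $r\in(0,1)$.}
\end{equation}
The condition $p>n-1$ enters through the following lemma.

\begin{lemma}\label{L:spheres}
There is $c=c(n,N,p)$ such that for every $v\in W^{1,p}(B_1,\R^N)$ there is a measurable set $G\subset(\frac12,\frac34)$ with $|G|\geq\frac18$ and, for all $r\in G$ and $\e\in(0,\frac18]$,
\begin{align}
\e\|Dv_\e\|_{L^\infty(S_r)}+\|v-v_\e\|_{L^\infty(S_r)}&\leq c\,\e^\gamma\|Dv\|_{L^p(B_1)},\label{eq:sph1}\\
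\|v-(v)_{B_1}\|_{L^\infty(S_r)}&\leq c\|Dv\|_{L^p(B_1)}.\label{eq:sph2}
\end{align}
\end{lemma}

\begin{proof}
Apply the weak type estimate for the one-dimensional maximal function to $r\mapsto\int_{S_r}|Dv|^p$. We obtain a set $G$ of the required measure such that
\begin{equation*}
\int_{B_{r+\e}\setminus B_{r-\e}}|Dv|^p\,dx\leq c\,\e\int_{B_1}|Dv|^p\,dx\qquad\mbox{for $r\in G$, $\e\leq\tfrac18$.}
\end{equation*}
For $x\in S_r$, H\"older's inequality yields
\begin{equation*}
|Dv_\e(x)|+|\partial_\e v_\e(x)|\leq c\fint_{B_\e(x)}|Dv|\,dy\leq c\,\e^{\gamma-1}\|Dv\|_{L^p(B_1)}.
\end{equation*}
After removing a null set from $G$, we have $v_\e\to v$ a.e.\ on $S_r$. Integration in $\e$ now gives \eqref{eq:sph1}. Estimate \eqref{eq:sph2} follows from the case $\e=\frac18$ and Poincar\'e's inequality.
\end{proof}

Given $z_0\in\K$, we may replace $f$ by $f(z_0+z)-f(z_0)-\langle\partial f(z_0),z\rangle$ and subtract $z_0x$ from $u$ and $g$. Minimality and Assumption~\ref{ass} are preserved, with a new $\nu$. For Theorem~\ref{T:1} we take $z_0$ from \eqref{eq:data}. For Theorem~\ref{T:2} we take $z_0=0$, so that \eqref{eq:exp} persists with a new $L$. Hence we assume
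\begin{equation*}
0\in\K,\qquad f(0)=0,\qquad\partial f(0)=0.
\end{equation*}

\begin{lemma}\label{L:approx}
There are convex functions $f_j\in C^1(\R^{N\times n})$ and $c>0$ with the following properties.
\begin{itemize}
\item[(i)] $c|z|^p\leq f_j(z)\leq C_j(1+|z|^p)$ and $f_j\uparrow f$ pointwise. On each compact subset of $\K$, $f_j=f$ for large $j$.
\item[(ii)] The quantity $e_j(z,A):=\langle\partial f_j(z)-\partial f_j(A),z-A\rangle$ satisfies
\begin{equation}\label{eq:mono}
e_j(z,A)\geq c(|z-A|^2+|z-A|^p)\qquad\mbox{for all $z,A$.}
\end{equation}
\item[(iii)] For each compact $\mathcal C\subset\K$ there are $j_0$ and $C$ such that
\begin{equation}\label{eq:stress}
|\partial f_j(z)-\partial f_j(A)|\leq C\big(e_j(z,A)^{\frac12}+e_j(z,A)\big)\qquad\mbox{for $j\geq j_0$, $A\in\mathcal C$ and all $z$.}
\end{equation}
\item[(iv)] Let $O$ be bounded and open, and let $u\in W^{1,p}(O,\R^N)$ have finite energy and minimize $\int_Of(Dv)$ in $u+W^{1,p}_0(O,\R^N)$. Then the minimizers $u_j$ of $\int_Of_j(Dv)$ in this class converge to $u$ weakly in $W^{1,p}(O,\R^N)$.
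\end{itemize}
\end{lemma}

\begin{proof}
Let $H(z):=\nu p^{-2}((1+|z|^2)^{p/2}-1)$. Then $h:=f-H$ is convex, lower semicontinuous and non-negative. Set
\begin{equation*}
f_j:=H+h_j,\qquad h_j(z):=\min_{z'}\big(h(z')+j|z-z'|\big).
\end{equation*}
The functions $h_j$ are convex and Lipschitz, they increase to $h$, and $h_j=h$ where $|\partial h|\leq j$. A subgradient of $h_j$ at $z$ is a subgradient of $h$ at a minimizing point $z'\in\K$, so it equals $\partial h(z')$. Thus $h_j\in C^1$ and (i) holds. Part (ii) follows from the corresponding inequality for $H$.

For (iii), put $\tau:=\partial f_j(z)-\partial f_j(A)$ and $k(\xi):=f_j(A+\xi)-f_j(A)-\langle\partial f_j(A),\xi\rangle\geq0$. By (i) there is $s_0>0$ such that $k(\xi)\leq C|\xi|^2$ for $|\xi|\leq s_0$, $A\in\mathcal C$ and large $j$. Convexity of $k$ gives $\langle\tau,\xi\rangle\leq e_j(z,A)+k(\xi)$. Hence $|\tau|\leq e_j(z,A)/s+Cs$ for all $s\in(0,s_0]$, and we optimize in $s$.

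For (iv), note that $\int_Of_j(Du_j)\leq\int_Of(Du)$, so $(u_j)$ is bounded in $W^{1,p}$. Every weak limit point $\bar u$ satisfies $\int_Of_i(D\bar u)\leq\int_Of(Du)$ for all $i$. Monotone convergence and strict convexity give $\bar u=u$.
\end{proof}

We call $v\in W^{1,p}(O,\R^N)$ a \emph{$j$-solution} in $O$ if $\sigma:=\partial f_j(Dv)\in L^{p'}$ is divergence-free. The maps $u_j$ above are $j$-solutions, and the notion is invariant under the rescaling $R^{-1}v(x_0+R\,\cdot)$. By convexity,
\begin{equation}\label{eq:convex}
\langle\sigma,Dv-z\rangle\geq f_j(Dv)-f_j(z)\geq-f_j(z)\qquad\mbox{for all $z\in\R^{N\times n}$.}
\end{equation}
The choices $z=0$ and $z=s\sigma/|\sigma|$, with $s>0$ small and fixed, show that
\begin{equation}\label{eq:control}
|Dv|^p+f_j(Dv)+|\sigma|\leq C(1+\langle\sigma,Dv\rangle)\qquad\mbox{and}\qquad\langle\sigma,Dv\rangle\geq0,
\end{equation}
with $C$ independent of $j$.

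\section{Partial regularity - Proof of Theorem~\ref{T:1}}

Theorems~\ref{T:1} and \ref{T:2} are both consequences of the following criterion.

\begin{theorem}\label{T:crit}
Let Assumption~\ref{ass} hold with $p>n-1$, and let $O$, $u$, $u_j$ be as in Lemma~\ref{L:approx}(iv). If the functions $\langle\partial f_j(Du_j),Du_j\rangle$ are bounded in $L^1_{\rm loc}(O)$, then conclusions (i) and (ii) of Theorem~\ref{T:1} hold for $u$ in $O$.
\end{theorem}

For a $j$-solution $v$ in a ball $B$ we define the excess
\begin{equation*}
E(v;B,A):=\fint_Be_j(Dv,A)\,dx.
\end{equation*}
We first prove an $\e$-regularity statement that is uniform in $j$.

\begin{lemma}\label{L:eps}
Let $A_0\in\K$ and $\alpha\in(0,1)$. There are $\e_0>0$, $j_0$, $C$ and a compact set $\mathcal C\subset\K$ with the following property. If $v$ is a $j$-solution in $B_R(x_0)$ with $j\geq j_0$, and
\begin{equation*}
|A-A_0|+E(v;B_R(x_0),A)\leq\e_0
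\end{equation*}
for some $A$, then on $B_{R/2}(x_0)$ the map $Dv$ takes values in $\mathcal C$ and $[Dv]_{C^{0,\alpha}}\leq CR^{-\alpha}$.
\end{lemma}

\begin{proof}
Let $\mathcal C\subset\mathcal C'\subset\K$ be closed balls about $A_0$ with different positive radii. Choose $j_0$ such that, for $j\geq j_0$, we have $f_j=f$ near $\mathcal C'$ and \eqref{eq:stress} holds for $A\in\mathcal C'$. In this proof the constants in $\lesssim$ depend only on $n,N,p,f$ and $\mathcal C'$.

\step1 Caccioppoli inequality.

Let $v$ be a $j$-solution in $B_\rho$, let $A\in\mathcal C'$ and $b\in\R^N$, and put $w:=v-b-Ax$ and $E:=E(v;B_\rho,A)$. We claim that
\begin{equation}\label{eq:cacc}
E(v;B_{\rho/2},A)\lesssim E^{\frac12}\Big(\rho^{-2}\fint_{B_\rho}|w|^2\,dx\Big)^{\frac12}+E^{1+\frac1p}.
\end{equation}
We may assume $\rho=1$ and $(w)_{B_1}=0$. Write $e:=e_j(Dv,A)$. We apply \eqref{eq:flux} to $w$ and $\partial f_j(Dv)-\partial f_j(A)$. By Chebyshev's inequality, the set $G$ of Lemma~\ref{L:spheres} for $w$ contains a radius $r$ for which \eqref{eq:flux} holds and
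\begin{equation*}
\int_{S_r}e\lesssim E,\qquad\int_{S_r}|w|^2\lesssim\int_{B_1}|w|^2.
\end{equation*}
By \eqref{eq:sph2} and \eqref{eq:mono}, $\|w\|_{L^\infty(S_r)}\lesssim E^{1/p}$. Now \eqref{eq:stress} gives
\begin{equation*}
\int_{B_r}e\lesssim\int_{S_r}(e^{\frac12}+e)|w|\lesssim E^{\frac12}\|w\|_{L^2(B_1)}+E^{1+\frac1p}.
\end{equation*}

\step2 Excess decay.

We claim that there is $C_*$ such that for every $k\geq1$ there is $\e_k>0$ with the following property. If $j\geq j_0$, $v$ is a $j$-solution in $B_R$, $A\in\mathcal C$ and $E:=E(v;B_R,A)\leq\e_k$, then there is $A'$ with
\begin{equation}\label{eq:decay}
|A'-A|^2\leq C_*E,\qquad E(v;B_{2^{-k}R},A')\leq C_*4^{-k}E.
\end{equation}
If $E=0$ we take $A'=A$. Suppose the claim fails for some $k$, with $C_*$ to be fixed below. After rescaling, there are $j_m$-solutions $v_m$ in $B_1$ and matrices $A_m\to\bar A$ in $\mathcal C$ for which no $A'$ satisfies \eqref{eq:decay}, while
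\begin{equation*}
0<\lambda_m^2:=E(v_m;B_1,A_m)\to0.
\end{equation*}
By \eqref{eq:mono}, a subsequence of $w_m:=\lambda_m^{-1}(v_m-(v_m)_{B_1}-A_mx)$ converges weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$ to some $w$ with $\|Dw\|_{L^2(B_1)}\lesssim1$.

Let $\tau_m:=\partial f_{j_m}(Dv_m)-\partial f(A_m)$, let $\omega$ be a modulus of continuity of $\partial^2f$ on $\mathcal C'$, and let $s>0$ be small. Where $|Dv_m-A_m|\leq s$, we have
\begin{equation*}
|\lambda_m^{-1}\tau_m-\partial^2f(A_m)Dw_m|\leq\omega(s)|Dw_m|.
\end{equation*}
On the remaining set, \eqref{eq:mono} and \eqref{eq:stress} bound the left-hand side by $C_s\lambda_m^{-1}e_{j_m}(Dv_m,A_m)$, whose integral tends to zero. Thus the left-hand side tends to zero in $L^1(B_1)$, and ${\rm div}(\partial^2f(\bar A)Dw)=0$. Interior estimates for elliptic systems with constant coefficients give
\begin{equation*}
|Dw(0)|\lesssim1,\qquad|w(x)-w(0)-Dw(0)x|\lesssim|x|^2\quad\mbox{in $B_{1/2}$.}
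\end{equation*}
Set $A_m':=A_m+\lambda_mDw(0)$, which lies in $\mathcal C'$ for large $m$, and
\begin{equation*}
\phi(\rho):=\limsup_{m\to\infty}\lambda_m^{-2}E(v_m;B_\rho,A_m').
\end{equation*}
Since $\|\tau_m\|_{L^1}+\|Dv_m-A_m\|_{L^1}\lesssim\lambda_m$, expanding $e_{j_m}(Dv_m,A_m')$ shows $\phi(1)\lesssim1$. We use \eqref{eq:cacc} with $A=A_m'$, divide by $\lambda_m^2$ and let $m\to\infty$. The superlinear term vanishes, and
\begin{equation*}
\phi(\rho/2)\lesssim\rho\,\phi(\rho)^{\frac12}\qquad\mbox{for $\rho\leq\tfrac12$.}
\end{equation*}
The numbers $\psi_i:=4^i\phi(2^{-i})$ thus satisfy $\psi_1\lesssim1$ and $\psi_{i+1}\lesssim\psi_i^{1/2}$. Hence $\sup_i\psi_i\lesssim1$. If $C_*$ was chosen large enough, independently of $k$, then $A_m'$ satisfies \eqref{eq:decay} for large $m$. This is a contradiction.

\step3 Iteration.

Fix $k$ with $C_*4^{-k}\leq4^{-k\alpha}$. For $x\in B_{R/2}(x_0)$ we have $E(v;B_{R/2}(x),A)\leq2^n\e_0$. If $\e_0$ is small, Step~2 produces inductively matrices $A^{(0)}=A,A^{(1)},\dots$ in $\mathcal C$ with
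\begin{equation*}
E(v;B_{2^{-ik-1}R}(x),A^{(i)})\leq2^n\e_04^{-ik\alpha},\qquad|A^{(i+1)}-A^{(i)}|^2\leq C_*2^n\e_04^{-ik\alpha}.
\end{equation*}
The lemma follows from \eqref{eq:mono} and Campanato's characterization of H\"older continuity.
\end{proof}

The next lemma shows that the excess is small on most balls.

\begin{lemma}\label{L:pack}
Let $v$ be a $j$-solution in $B_1$ with $\int_{B_1}\langle\sigma,Dv\rangle\leq\Lambda$. If $B^1,\dots,B^m\subset B_{1/2}$ are disjoint balls of radius $R\leq\frac1{32}$, then
\begin{equation*}
\sum_{i=1}^mE(v;B^i,(Dv)_{B^i})\leq CR^{\gamma-n},\qquad C=C(n,N,p,f,\Lambda).
\end{equation*}
\end{lemma}

\begin{proof}
Put $F:=f_j(Dv)$, $\e:=4R$ and
\begin{equation*}
d(x,y):=F(y)-F(x)-\langle\sigma(x),Dv(y)-Dv(x)\rangle\geq0.
\end{equation*}
For every ball $B$ we have $E(v;B,(Dv)_B)=\fint_B\fint_Bd(x,y)\,dy\,dx$. Also $\varrho_\e(x-y)\geq cR^{-n}$ for $x,y\in B^i$. Hence, for a.e.\ $r\in(\frac12,\frac34)$, estimate \eqref{eq:flux} gives
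\begin{align*}
cR^n\sum_iE(v;B^i,(Dv)_{B^i})&\leq\int_{B_r}\int\varrho_\e(x-y)d(x,y)\,dy\,dx=\int_{B_r}F_\e-F+\langle\sigma,Dv-Dv_\e\rangle\,dx\\
&\leq\int_{B_{r+\e}\setminus B_r}F\,dx+\|v-v_\e\|_{L^\infty(S_r)}\int_{S_r}|\sigma|\,d\mathcal H^{n-1}.
\end{align*}
We integrate over $r\in G$, with $G$ from Lemma~\ref{L:spheres}. By \eqref{eq:sph1} and \eqref{eq:control}, the right-hand side then becomes at most $C(\e+\e^\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
By scaling and a countable covering, we may assume $B_1\Subset O$ and consider only points of $B_{1/4}$. For $x\in B_{1/4}$ and $R\leq\frac1{32}$ let
\begin{equation*}
\mathcal E(x,R):=\liminf_{j\to\infty}E(u_j;B_R(x),(Du_j)_{B_R(x)}).
\end{equation*}
By \eqref{eq:mono} and weak lower semicontinuity,
\begin{equation}\label{eq:osc}
\fint_{B_R(x)}|Du-(Du)_{B_R(x)}|^2\,dy\leq C\mathcal E(x,R).
\end{equation}
Let $\delta\in(0,\frac\gamma2)$ and $Z^\delta_R:=\{x\in B_{1/4}:\mathcal E(x,R)>R^\delta\}$. Lemma~\ref{L:pack}, applied to $u_j$ with $j$ large, shows that a $2R$-separated subset of $Z_R^\delta$ has at most $CR^{\gamma-n-\delta}$ points. So $Z_R^\delta$ is covered by that many balls of radius $2R$. Consequently
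\begin{equation*}
\mathcal H^{n-\gamma+2\delta}(Z^\delta)=0\qquad\mbox{for}\quad Z^\delta:=\bigcap_{l\geq5}\bigcup_{k\geq l}Z^\delta_{2^{-k}},
\end{equation*}
and $Z:=\bigcap_\delta Z^\delta$ has dimension at most $n-\gamma=n-1+\frac{n-1}p$.

Let $x\in B_{1/4}\setminus Z$. Then $\mathcal E(x,2^{-k})\leq2^{-k\delta}$ for some $\delta>0$ and all large $k$. By \eqref{eq:osc}, $x$ is a Lebesgue point of $Du$, with some value $A_0\in\overline\K$. Suppose $A_0\in\K$. For a suitably small dyadic $R$, the hypothesis of Lemma~\ref{L:eps} with $\alpha=\frac12$ then holds on $B_R(x)$ for infinitely many $u_j$. Letting $j\to\infty$, we see that $x$ belongs to the regular set of $u$. This proves (ii). Since $Du\in\K$ almost everywhere, the regular set has full measure.

Finally, near a regular point $Du$ stays in a compact subset of $\K$. There $u$ satisfies the Euler--Lagrange system, and so it is a $j$-solution for all large $j$. Its excess on small balls tends to zero, by continuity of $Du$. Lemma~\ref{L:eps} therefore gives $C^{1,\alpha}$-regularity near this point for every $\alpha<1$.
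\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1}]
Take $O=\Omega$ and $\sigma_j:=\partial f_j(Du_j)$. Testing with $u_j-g$ gives $\int_\Omega\langle\sigma_j,Du_j\rangle=\int_\Omega\langle\sigma_j,Dg\rangle$. By \eqref{eq:convex} with $z=\lambda Dg$,
\begin{equation*}
(\lambda-1)\int_\Omega\langle\sigma_j,Du_j\rangle\,dx=\int_\Omega\langle\sigma_j,\lambda Dg-Du_j\rangle\,dx\leq\int_\Omega f(\lambda Dg)\,dx<\infty.
\end{equation*}
Hence Theorem~\ref{T:crit} applies.
\end{proof}

\section{Local minimizers - Proof of Theorem~\ref{T:2}}\label{sec:exp}

Below the critical growth, the energy alone controls the stress in the interior.

\begin{lemma}\label{L:stress}
Let $f$ be as in Theorem~\ref{T:2}, and let $v$ be a $j$-solution in $B_1$ with $\int_{B_1}f_j(Dv)\leq\Lambda$, where $\Lambda\geq1$. Then
\begin{equation*}
\int_{B_{1/2}}\langle\sigma,Dv\rangle\,dx\leq C(n,N,p,\nu,L,\beta,\Lambda).
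\end{equation*}
\end{lemma}

\begin{proof}
Let $G$ be the set of Lemma~\ref{L:spheres} for $v$. The function
\begin{equation*}
I(r):=\int_{G\cap(0,r)}\int_{S_s}|\sigma|\,d\mathcal H^{n-1}\,ds
\end{equation*}
is non-decreasing and absolutely continuous on $[0,1]$, because $\sigma\in L^1(B_1)$.

\step1 A family of differential inequalities.

For $k\geq3$ let $v^k:=v_{2^{-k}}$. By \eqref{eq:sph1} there is $C_0\geq1$ such that, with $M_k:=C_02^{k(n-1)/p}$,
\begin{equation*}
|Dv^k|\leq M_k\quad\mbox{and}\quad|v-v^k|\leq2^{-k}M_k\qquad\mbox{a.e.\ on $S_r$, for $r\in G$.}
\end{equation*}
On these spheres we use \eqref{eq:convex} with $z=Dv^k+M_k\sigma/|\sigma|$, reading $\sigma/|\sigma|$ as $0$ where $\sigma=0$. This gives
\begin{equation*}
\langle\sigma,Dv-Dv^k\rangle\geq M_k|\sigma|-L\exp((2M_k)^\beta).
\end{equation*}
On the rest of $B_{3/4}$ we use $\langle\sigma,Dv-Dv^k\rangle\geq-f_j(Dv^k)$. By Jensen's inequality, $\int_{B_{3/4}}f_j(Dv^k)\leq\Lambda$. We insert both lower bounds into \eqref{eq:flux} for $v-v^k$ and divide by $M_k\geq1$:
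\begin{equation}\label{eq:ode}
I(r)\leq T_k+2^{-k}I'(r)\quad\mbox{for a.e.\ $r\in G$,}\qquad T_k:=\Lambda+L|B_1|\exp((2M_k)^\beta).
\end{equation}

\step2 Conclusion.

By \eqref{eq:ode}, $(\log I)'\geq2^{k-1}$ a.e.\ on $G\cap\{I\geq2T_k\}$. Therefore
\begin{equation*}
|G\cap\{2T_k\leq I<2T_{k+1}\}|\leq2^{1-k}\log T_{k+1}\leq C2^{-k(1-\beta\frac{n-1}p)}.
\end{equation*}
The right-hand side is summable since $\beta<\frac p{n-1}$. As $I$ is finite and $T_k\to\infty$, there is $k_0$, depending only on the listed quantities, such that $|G\cap\{I\geq2T_{k_0}\}|\leq\frac1{16}$. The set $G':=G\cap\{I<2T_{k_0}\}$ has measure at least $\frac1{16}$, and $\int_{G'}I'\leq2T_{k_0}$. So $\int_{S_r}|\sigma|\leq32T_{k_0}$ for a set of radii $r\in G$ of positive measure. We conclude by \eqref{eq:flux} for $v-(v)_{B_1}$ and \eqref{eq:sph2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
Let $O\Subset\Omega$ be a ball. Then $u\in W^{1,p}(O,\R^N)$ minimizes the energy on $O$ for its own boundary values, and the maps $u_j$ of Lemma~\ref{L:approx}(iv) satisfy $\int_Of_j(Du_j)\leq\int_Of(Du)$. Lemma~\ref{L:stress}, rescaled to balls in $O$, verifies the hypothesis of Theorem~\ref{T:crit}. It remains to cover $\Omega$ by countably many balls $O$.
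\end{proof}

\section{Singular minimizers - Proof of Theorem~\ref{T:3}}

The counterexample is built from the following object. We write $x=(x_1,x')\in\R\times\R^{n-1}$. For a compact convex set $K\subset\R^{N\times n}$ with $0$ in its interior, let $\|z\|_K:=\inf\{t>0:z\in tK\}$.

\begin{lemma}\label{L:tube}
There is an absolute constant $N_0$ such that for $n\geq2$ and $N\geq N_0$ there are a set $K$ as above, a number $\kappa\in(0,1)$, a Lipschitz map $U:\R^n\to\R^N$ and a non-zero, locally bounded, divergence-free field $\sigma:\R^n\to\R^{N\times n}$ with the following properties.
\begin{itemize}
\item[(i)] $U$ and $\sigma$ vanish outside $\R\times(-1,1)^{n-1}$.
\item[(ii)] $U(x+e_1)=U(x)$ and $\sigma(x+e_1)=\kappa\sigma(x)$.
\item[(iii)] With $\omega:=\langle\sigma,DU\rangle$, we have almost everywhere
\begin{equation*}
\|DU\|_K\leq1\qquad\mbox{and}\qquad\langle\sigma,z\rangle\leq\omega\|z\|_K\quad\mbox{for all $z\in\R^{N\times n}$.}
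\end{equation*}
\end{itemize}
\end{lemma}

\begin{proof}
In Steps~1--3 we work in the plane. We arrange parallelograms in a periodic chain and attach one component of $U$ and one row of $\sigma$ to each. A single row satisfies the required inequality only on part of its parallelogram. On the other part it is dominated by the much larger rows of its predecessors.

\step1 One cell.

For $P\in\R^2$ and linearly independent $a,b\in\R^2$, let
\begin{equation*}
\Pi=\Pi(P;a,b):=\{P+ta+sb\,:\,|s|+|t|<1\}.
\end{equation*}
We call $P\pm a$ the \emph{entries} and $P\pm b$ the \emph{exits} of this cell. For $\theta\in(0,1)$ we consider the subsets
\begin{equation*}
I:=\Pi(P;a,\theta b),\qquad O:=\Pi(P;(1-\theta)a,b).
\end{equation*}
In the coordinates $(s,t)$, define the continuous, compactly supported, piecewise affine functions
\begin{align*}
w&:={\rm sgn}(t)\min\{|t|,(2-2|s|-|t|)_+\},\\
\psi&:=-{\rm sgn}(s)\min\{1-|s|-|t|,\ \theta(1-|s|),\ |s|/\theta\}\,\mathbf 1_\Pi.
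\end{align*}
The field $\tau:=(\partial_s\psi)a-(\partial_t\psi)b$ is divergence-free and piecewise constant, and it vanishes outside $\Pi$.

The pair $(\partial_sw,\partial_tw)$ equals $(0,1)$ in $\Pi$, and it equals $(\pm2,-1)$ or $(0,0)$ outside $\Pi$. In $\Pi\setminus I$ the third term in the definition of $\psi$ is not the minimum. Hence $(\partial_s\psi,\partial_t\psi)$ equals $(\theta,0)$ in $O\setminus I$ and $(1,\pm1)$ in $\Pi\setminus(O\cup I)$. Since
\begin{equation*}
\tau(x)\cdot\nabla w(y)=\partial_s\psi(x)\partial_tw(y)-\partial_t\psi(x)\partial_sw(y),
\end{equation*}
the quantity $\Delta(x,y):=\tau(x)\cdot(\nabla w(x)-\nabla w(y))$ has the following properties for $x,y$ outside a null set:
\begin{itemize}
\item[(a)] $\Delta=0$ if $x\notin\Pi$ or $y\in\Pi$;
\item[(b)] $\Delta\geq0$ if $x\notin I$;
\item[(c)] $\Delta>0$ if $x\in O\setminus I$ and $y\notin\Pi$;
\item[(d)] $\Delta>0$ if $x\in\Pi\setminus I$ and $\nabla w(y)=0$.
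\end{itemize}

\step2 A chain of cells.

We construct cells $(\Pi_i)_{i\in\Z}$ with $\Pi_{i+10}=\Pi_i+2e_1$, non-empty sets $J(i)\subset\{i-10,\dots,i-1\}$, and $\theta\in(0,1)$ such that
\begin{equation}\label{eq:chain}
\bigcap_{l\in J(i)}\Pi_l\subset\Pi_i\qquad\mbox{and}\qquad I_i\subset\bigcap_{l\in J(i)}O_l.
\end{equation}
Let $P_k:=(k,(-1)^k)$ and $\Gamma(x_1,x_2):=(x_1+1,-x_2)$, so that $\Gamma P_k=P_{k+1}$. For the rest of this step we use the affine coordinates in which
\begin{equation*}
P_0=(0,0),\qquad P_{-1}=(-1,-1),\qquad P_{-2}=(1,2).
\end{equation*}
For small $\e>0$ consider the rectangles
\begin{equation*}
R_1:=(-2-\e,\e)^2,\qquad R_2:=(-\e,2+\e)\times(-\e,4+\e).
\end{equation*}
They are centered at $P_{-1}$ and $P_{-2}$, and $R_1\cap R_2=(-\e,\e)^2$. We regard them as cells for which $(\e,\e)$ is an exit of $R_1$ and $(-\e,-\e)$ is an exit of $R_2$. Transporting entries and exits by $\Gamma$, write
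\begin{equation*}
\Gamma^mR_m=\Pi(0;a_m,b_m),\qquad m=1,2.
\end{equation*}
As $\e\to0$, the pairs $(a_m,b_m)$ converge to linearly independent pairs. Let $c:=(1,1)$. Fix $d=(d_1,-d_2)$ with $d_1,d_2>0$ that is not parallel to the limit of $a_1$ or of $a_2$. For $m=1,2$, define
\begin{align*}
\Pi_1&:=\Pi(0;\e c,\sqrt\e\,d),&J(1)&:=\{-1,-5\},\\
\Pi_{1+m}&:=\Pi(0;\sqrt\e\,d,a_m),&J(1+m)&:=\{1\},\\
\Pi_{3+m}&:=\Pi(0;a_m,b_m),&J(3+m)&:=\{1+m\},
\end{align*}
and extend by $\Pi_{i+5}:=\Gamma\Pi_i$ and $J(i+5):=J(i)+5$. Then $\Pi_{-1}=R_1$ and $\Pi_{-5}=R_2$. It suffices to verify \eqref{eq:chain} for $1\leq i\leq5$.

We have
\begin{equation*}
(1,-1)=\mu c+\frac2{d_1+d_2}d,\qquad\mu=\frac{d_2-d_1}{d_1+d_2}\in(-1,1).
\end{equation*}
Thus $\pm(\e,-\e)\in\Pi_1$ for small $\e$, and so $R_1\cap R_2\subset\Pi_1$. The cell $\Pi_{1+m}$ contains a disc about $0$ with radius of order $\sqrt\e$. Hence it contains $\pm\e c$, and therefore $\Pi_1$. Similarly, $\Pi_{3+m}$ contains $\pm\sqrt\e\,d$, and therefore $\Pi_{1+m}$. This proves the first inclusion in \eqref{eq:chain} for small $\e$, which we now fix.

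For $l\in J(i)$, the center of $\Pi_i$ lies in $\Pi_l$. Each entry of $\Pi_i$ either lies in $\Pi_l$ or is an exit of $\Pi_l$. The exits of $\Pi_l$ always belong to $\overline O_l$, and $O_l$ increases to $\Pi_l$ as $\theta\downarrow0$. So for small $\theta$ all four vertices of $I_i$ lie in $\overline O_l$. This gives the second inclusion.

\step3 The planar fields.

Let $w_i$ and $\tau_i$ be the functions of Step~1 for $\Pi_i$. Choose an even integer $T$ so large that, for every $i$, the set $\bigcup_{l=i-10}^i{\rm supp}\,w_l$ has diameter less than $T$ and lies in $\{|x_2|<T\}$. Put
\begin{equation*}
N_0:=5T,\qquad W_i:=\sum_{k\in\Z}w_i(\cdot-kTe_1),\qquad\Pi_i^*:=\Pi_i+T\Z e_1.
\end{equation*}
Then $W_{i+N_0}=W_i$. By \eqref{eq:chain} and the choice of $T$,
\begin{equation}\label{eq:chainper}
\bigcap_{l\in J(i)}\Pi_l^*\subset\Pi_i^*.
\end{equation}
Properties (a)--(d) hold for $\Delta_i(x,y):=\tau_i(x)\cdot(\nabla W_i(x)-\nabla W_i(y))$, with $\Pi_i^*$ and $W_i$ in the conditions on $y$. Let $[i]\in\{1,\dots,N_0\}$ be the residue of $i$ modulo $N_0$. For $\lambda\geq2$ set
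\begin{equation*}
U:=(W_1,\dots,W_{N_0}),\qquad\sigma:=\sum_{i\in\Z}\lambda^{-i}e_{[i]}\otimes\tau_i.
\end{equation*}
The sum is locally finite, $\sigma$ is divergence-free, and $\sigma(x+Te_1)=\lambda^{-N_0}\sigma(x)$. Moreover,
\begin{equation}\label{eq:sum}
\langle\sigma(x),DU(x)-DU(y)\rangle=\sum_{i\in\Z}\lambda^{-i}\Delta_i(x,y).
\end{equation}

Fix $x,y$ outside the exceptional null set. We show by induction on $i$:
\begin{quote}
If $\Delta_l=0$ for all $l<i$, then $\Delta_i\geq0$. If in addition $\Delta_i=0$ and $x\in O_i$, then $y\in\Pi_i^*$.
\end{quote}
For very negative $i$ this is trivial, because $x\notin\Pi_i$. If $x\notin I_i$, it follows from (b) and (c). If $x\in I_i$, then $x\in O_l$ for all $l\in J(i)$ by \eqref{eq:chain}. The induction hypothesis gives $y\in\Pi_l^*$ for these $l$. Hence $y\in\Pi_i^*$ by \eqref{eq:chainper}, and $\Delta_i=0$ by (a). This completes the induction.

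So the first non-zero term in \eqref{eq:sum}, if there is one, is positive. The functions $\Delta_i$ take only finitely many values altogether. We may therefore fix $\lambda$ so large that the sum is always at least half of its first non-zero term.

Now let $x\in\bigcup_i\Pi_i$, and let $i$ be the least index with $x\in\Pi_i$. Then $|\sigma(x)|\leq C\lambda^{-i}$, and $x\notin I_i$ by \eqref{eq:chain}. For $y$ outside the support of $U$, property (d) shows that $\lambda^{-i}\Delta_i$ is the first non-zero term. In particular $\sigma(x)\neq0$. Altogether there is $c_0>0$ such that, for a.e.\ $x$ and $y$,
\begin{equation}\label{eq:calib}
\langle\sigma(x),DU(y)\rangle\leq\langle\sigma(x),DU(x)\rangle\qquad\mbox{and}\qquad c_0|\sigma(x)|\leq\langle\sigma(x),DU(x)\rangle.
\end{equation}

\step4 Conclusion.

We replace $U,\sigma$ by $T^{-1}U(T\cdot),\sigma(T\cdot)$, and add zero components if $N>N_0$. If $n\geq3$, let $Q:=(-\frac12,\frac12)^{n-2}$ and choose $\chi\in C_c^\infty(2Q)$ with $0\leq\chi\leq1$ and $\chi=1$ on $Q$. We multiply $U$ by $\chi(x_3,\dots,x_n)$, and we extend $\sigma$ by zero columns and multiply it by $\mathbf 1_Q(x_3,\dots,x_n)$. The new field is divergence-free, and \eqref{eq:calib} remains true because $0\leq\chi\leq1$. Let $K$ be the closed convex hull of the essential range of $DU$ and the ball $\{|z|\leq c_0\}$. Then (iii) follows from \eqref{eq:calib}.
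\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:3}]
Take $K,\kappa,U,\sigma,\omega$ from Lemma~\ref{L:tube}. By (iii), $\omega\geq0$, and $\omega>0$ where $\sigma\neq0$. Multiplying $\sigma$ by a positive constant, we may assume $\omega\leq1$ on $\{x_1>0\}$. Fix exponents
\begin{equation*}
\frac p{n-1}<\beta_1<\beta_2<\beta.
\end{equation*}

\step1 The tubes and the integrand.

We choose inductively points $y_k\in(0,1)^{n-1}$ and increasing integers $M_k\geq2^k$, and put
\begin{equation*}
\ell_k:=M_k^{-\beta_1},\qquad\Lambda_k:=\exp(M_k^{\beta_2}),\qquad D_k:=y_k+[-\ell_k,\ell_k]^{n-1}.
\end{equation*}
Fix a dense sequence in $(0,1)^{n-1}$, and let $y_k$ be its first element outside $D_1\cup\dots\cup D_{k-1}$. Then take $M_k\geq\sum_{l<k}\Lambda_l$ so large that $D_k$ lies in $(0,1)^{n-1}$, is disjoint from the earlier cubes, and has measure at most $2^{-k}\delta$. The union of the cubes $D_k$ is dense in $(0,1)^{n-1}$. Set
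\begin{equation*}
T_k:=(0,1)\times D_k,\qquad\Sigma:=\Omega\setminus\bigcup_kT_k,
\end{equation*}
so that $|\Sigma|\geq1-\delta$.

Let $h_k$ be a mollification of $\Lambda_k(\|\cdot\|_K-M_k)_+$ with an even kernel of radius at most one. By Jensen's inequality, for a small enough radius,
\begin{equation*}
0\leq h_k(z)-\Lambda_k(\|z\|_K-M_k)_+\leq2^{-k}.
\end{equation*}
Define
\begin{equation*}
f(z):=(1+|z|^2)^{\frac p2}+\sum_{k\geq1}h_k(z).
\end{equation*}
The sum is locally finite and its terms are convex. Thus $f$ is smooth and satisfies Assumption~\ref{ass}. Since the $M_k$ are distinct positive integers,
\begin{equation*}
\sum_kh_k(z)\leq1+\|z\|_K^2\exp(\|z\|_K^{\beta_2}).
\end{equation*}
As $\beta_2<\beta$, this gives \eqref{eq:exp}.

\step2 The minimizer.

Let $X_k(x):=\ell_k^{-1}(x_1,x'-y_k)$. On $\Omega$ we set
\begin{equation*}
\sigma_k:=\tfrac12\Lambda_k\,\sigma\circ X_k,\qquad\omega_k:=\tfrac12\Lambda_k\,\omega\circ X_k,\qquad V:=\sum_kM_k\ell_k\,U\circ X_k.
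\end{equation*}
The functions with index $k$ vanish outside $T_k$, and $0\leq\omega_k\leq\frac12\Lambda_k$. Consider the functional
\begin{equation*}
\mathcal G[v]:=\int_\Omega G(x,Dv)\,dx,\qquad G(x,z):=f(z)+\sum_k\big(M_k\omega_k(x)-\langle\sigma_k(x),z\rangle\big).
\end{equation*}
At each point at most one summand is non-zero. By Lemma~\ref{L:tube}(iii), it is at least $\omega_k(M_k-\|z\|_K)$. Since $\omega_k(\|z\|_K-M_k)_+\leq\frac12f(z)$, we obtain
\begin{equation}\label{eq:G}
G(x,z)\geq\tfrac12f(z)+\sum_k\omega_k(x)(M_k-\|z\|_K)_+.
\end{equation}
On $T_k$ we have $\langle\sigma_k,DV\rangle=M_k\omega_k$ and $\|DV\|_K\leq M_k$. Using $p\geq2$, this gives
\begin{equation*}
G(x,DV)=f(DV)\leq CM_k^p+M_k\sum_{l<k}\Lambda_l\leq CM_k^p\qquad\mbox{on $T_k$.}
\end{equation*}
Therefore $V\in W^{1,p}(\Omega,\R^N)$ and
\begin{equation*}
\mathcal G[V]\leq f(0)+C\sum_kM_k^{p-(n-1)\beta_1}<\infty.
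\end{equation*}
The integrand $G$ is non-negative and convex in $z$, and it is $p$-coercive by \eqref{eq:G}. The direct method, applied to maps with mean zero, yields a minimizer $u$ of $\mathcal G$ over all of $W^{1,p}(\Omega,\R^N)$. By \eqref{eq:G}, $\mathcal F[u]\leq2\mathcal G[u]<\infty$.

We check that $u$ is a local minimizer of $\mathcal F$. Let $\varphi\in W^{1,1}(\Omega,\R^N)$ have compact support. We may assume $\mathcal F[u+\varphi]<\infty$, so that $\varphi\in W^{1,p}(\Omega,\R^N)$. Each $\sigma_k$ is bounded and divergence-free, hence $\int_{T_k}\langle\sigma_k,D\varphi\rangle\,dx=0$. Summing the contributions of the tubes $T_k$ and of $\Sigma$, we find
\begin{equation*}
\mathcal F[u+\varphi]-\mathcal F[u]=\mathcal G[u+\varphi]-\mathcal G[u]\geq0.
\end{equation*}

\step3 The singular set.

Suppose that $Du$ is bounded in a ball $B\subset\Omega$ about a point $(x_1,x')\in\Sigma$. The closed cubes $D_k$ have dense union, their diameters tend to zero, and none contains $x'$. So every neighborhood of $x'$ contains infinitely many of them. For infinitely many $k$, the ball $B$ thus contains a full period $(i\ell_k,(i+1)\ell_k)\times D_k$ with an integer $0\leq i\leq\ell_k^{-1}$, and $\|Du\|_K\leq M_k-1$ on $B$. By \eqref{eq:G} and Lemma~\ref{L:tube}(ii),
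\begin{equation*}
\mathcal G[u]\geq\int_B\omega_k\,dx\geq\tfrac12\Lambda_k\,\kappa^{1/\ell_k}\,\ell_k^n\int_{\{0<x_1<1\}}\omega\,dx=cM_k^{-n\beta_1}\exp\big(M_k^{\beta_2}-|\log\kappa|\,M_k^{\beta_1}\big),
\end{equation*}
where $c>0$ does not depend on $k$. The right-hand side tends to infinity because $\beta_2>\beta_1$. This contradicts $\mathcal G[u]<\infty$ and finishes the proof.
\end{proof}

\end{document}
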